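\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}^{2}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\title{Almost-K\"ahler anti-self-dual metrics on blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the connected sum of any compact symplectic 4-manifold with sufficiently many copies of $\CPb$ carries a strictly almost-K\"ahler anti-self-dual metric. We also find a scalar-flat K\"ahler metric on a one-point blow-up of an elliptic ruled surface. This answers a question of Rollin and Singer, and it completes I.~Kim's classification of the 4-manifolds that carry an almost-K\"ahler anti-self-dual metric as well as a metric of positive scalar curvature.
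\end{abstract}
\maketitle

\section{\large\textbf{Introduction}}

The Hodge star of an oriented Riemannian 4-manifold $(M,g)$ splits the 2-forms as
\[\Lambda^{2}=\Lambda^{+}\oplus\Lambda^{-},\]
and the Weyl curvature splits accordingly into trace-free symmetric endomorphisms $W_{\pm}$ of $\Lambda^{\pm}$. The metric is anti-self-dual (ASD) when $W_{+}=0$. The most general existence theorem for this conformally invariant equation is that of Taubes \cite{Ta}: if $X$ is compact and oriented, it can be solved on $X\#n\CPb$ once $n$ is large.

A metric is almost-K\"ahler if it equals $\omega(\cdot,J\cdot)$ for a symplectic form $\omega$ and an almost-complex structure $J$. The orientation is then the one given by $\omega^{2}$. The basic almost-K\"ahler ASD metrics are the scalar-flat K\"ahler metrics, and the others are called strictly almost-K\"ahler.

Inyoung Kim \cite{Ki} used Seiberg-Witten theory to list the manifolds that can carry an almost-K\"ahler ASD metric together with some other metric of positive scalar curvature. The main theorem of \cite{Ki} also gives existence on every manifold of the list except
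\[(S^{2}\times T^{2})\#n\CPb,\qquad n=1,2,3.\]
The cases $n=2,3$ are in fact covered by the scalar-flat K\"ahler metrics of Rollin and Singer \cite[Theorem B]{RS}. Their construction needs at least two blow-ups, and they asked whether a one-point blow-up of $\mathbb{P}(L_{1}\oplus L_{2})$ over an elliptic curve can be scalar-flat K\"ahler. We show that it can. The proof is an estimate of an $\alpha$-invariant, combined with an existence criterion that rests on the work of Chen and Cheng \cite{CC}.

Much less is known without the hypothesis of positive scalar curvature. The compact strictly almost-K\"ahler examples that we know of in the literature live on rational or ruled surfaces \cite{Ki,BL}, or on $K3\#n\CPb$ with $n\geq3$, where Kim \cite{Ki2} showed that some of the conformal classes of Donaldson and Friedman \cite{DF} are almost-K\"ahler. Taubes' theorem does not by itself supply more, because an ASD conformal class on a symplectic manifold need not contain an almost-K\"ahler metric. Bishop and LeBrun \cite{BL} showed that this can fail even for deformations of scalar-flat K\"ahler metrics. We prove that, up to blowing up, the existence of a symplectic form is nevertheless the only obstruction.

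The idea of cancelling $W_{+}$ by attaching many small, suitably rotated copies of $\CPb$ is Taubes'. The use of gluing parameters to remove obstructions goes back to \cite{DF}, and the analysis of ASD connected sums in weighted spaces to Floer \cite{Fl} and Kovalev and Singer \cite{KS}. What we add is a version of the construction that is done in a single step, with local estimates independent of the number of summands. These estimates are strong enough to keep a self-dual harmonic 2-form away from zero. Our results are the following.

\begin{Theorem}\label{T:class}
Let $M$ be a compact connected 4-manifold which carries a metric of positive scalar curvature. The following are equivalent.
\begin{enumerate}
\item[(a)] $M$ carries an almost-K\"ahler ASD metric.
\item[(b)] $M$ carries a scalar-flat K\"ahler metric.
\item[(c)] $M$ is diffeomorphic to one of
\begin{itemize}
\item $\CP^{2}\#n\CPb$ with $n\geq10$;
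\item an orientable $S^{2}$-bundle over a Riemann surface $\Sigma_{\mathbf g}$ of genus $\mathbf g\geq2$;
\item $(S^{2}\times\Sigma_{\mathbf g})\#n\CPb$ with $\mathbf g\geq1$ and $n\geq1$.
\end{itemize}
\end{enumerate}
Every manifold in {\rm(c)}, with the possible exception of $\CP^{2}\#10\CPb$, carries a strictly almost-K\"ahler ASD metric.
\end{Theorem}

\begin{Theorem}\label{T:stable}
Let $(X,\omega_{X})$ be any compact connected symplectic 4-manifold. For all sufficiently large $n$, the manifold $X\#n\CPb$ carries a strictly almost-K\"ahler ASD metric.

Moreover, fix a metric $g_{X}$ compatible with $\omega_{X}$ and a number $\kappa>0$. For $n$ large, the summands can be attached inside disjoint balls of total volume less than $\kappa$, outside of which the new metric and symplectic form are within $\kappa$ of $g_{X}$ and $\omega_{X}$ in the $C^{0}$ norm.
\end{Theorem}

For instance, $X$ may be a surface of general type, or may have odd first Betti number. Since Gompf \cite{Go} realized every finitely presented group by a compact symplectic 4-manifold, we also get the following.

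\begin{Corollary}
Every finitely presented group is the fundamental group of a compact strictly almost-K\"ahler ASD 4-manifold.
\end{Corollary}

We do not decide whether $\CP^{2}\#10\CPb$ has a strictly almost-K\"ahler ASD metric, and we give no explicit bound for $n$ in Theorem \ref{T:stable}. Theorem \ref{T:class} is proved in Section 3, and Theorem \ref{T:stable} in Sections 4--6.

\section{\large\textbf{Geometry of anti-self-dual metrics}}

This section collects the general facts we need. We write $\Delta=dd^{*}+d^{*}d$, and $s$ is the scalar curvature. Self-dual 2-forms satisfy the Weitzenb\"ock formula
\begin{equation}\label{E:weitz}
\Delta\xi=\nabla^{*}\nabla\xi-2W_{+}(\xi)+\frac{s}{3}\xi.
\end{equation}
If $\omega$ is closed, self-dual and nowhere zero, then $|\omega|_{g}\,g/\sqrt2$ is almost-K\"ahler with symplectic form $\omega$. For $0\neq\eta\in\Lambda^{+}$, let $q(\eta)$ be the trace-free part of the orthogonal projection of $\Lambda^{+}$ onto $\R\eta$. A K\"ahler metric with K\"ahler form $\omega$ has
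\begin{equation}\label{E:kahler}
W_{+}=\frac{s}{4}\,q(\omega).
\end{equation}

\begin{Theorem}\label{T:kim}
{\rm(I. Kim \cite[Theorems 1 and 6]{Ki})}
\begin{enumerate}
\item[(i)] In Theorem \ref{T:class}, {\rm(a)} implies {\rm(c)}.
\item[(ii)] A compact scalar-flat K\"ahler surface with $c_{1}\neq0$ in real cohomology and no nonzero holomorphic vector field carries strictly almost-K\"ahler ASD metrics, provided its Euler characteristic and signature satisfy $-9\chi>13\tau$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{T:blow}
{\rm(J. Kim, LeBrun, Pontecorvo \cite{KP,KLP})} Every blow-up of a non-minimal compact scalar-flat K\"ahler surface carries a scalar-flat K\"ahler metric.
\end{Theorem}

Let $\cV_{g}$ be the rank 5 bundle of trace-free symmetric endomorphisms of $\Lambda^{+}_{g}$. Any other metric is $g'=g(A\cdot,A\cdot)$ for a unique positive $g$-symmetric $A$, and we always use the isometry $A$ to identify $\cV_{g'}$ with $\cV_{g}$. For a small symmetric 2-tensor $k$ we can then write
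\[W_{+}(g+k)=W_{+}(g)+D_{g}k+Q_{g}(k),\]
where $D_{g}$ is the linearization. In coordinates, $W_{+}(g')$ is a sum of terms linear in $\partial^{2}g'$ or quadratic in $\partial g'$, whose coefficients are smooth functions of $g$ and $g'$. Let $\cC^{j}$ denote the H\"older space $C^{j,1/2}$, with norm $\|\cdot\|_{j}$. On a ball of fixed size, for metrics which are uniformly positive and bounded in $\cC^{2}$, it follows that
\begin{align}
\|D_{g'}k-D_{g}k\|_{0}&\leq C\|g'-g\|_{2}\|k\|_{2},\label{E:lin}\\
\|Q_{g}(k)-Q_{g}(k')\|_{0}&\leq C(\|k\|_{2}+\|k'\|_{2})\|k-k'\|_{2}\quad\text{for small }k,k'.\label{E:quad}
\end{align}

If $g$ is ASD, then diffeomorphism invariance and conformal invariance give
\begin{equation}\label{E:inv}
D_{g}(\mathcal{L}_{V}g)=0,\qquad D_{\phi g}(\phi k)=\phi^{-1}D_{g}k
\end{equation}
for vector fields $V$ and positive functions $\phi$. The ASD deformation complex is elliptic \cite{KK}: at a covector $\vartheta\neq0$ the symbol of $D_{g}$ is onto, and its kernel consists of the tensors
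\begin{equation}\label{E:ker}
\vartheta\otimes V+V\otimes\vartheta+cg,\qquad V\in T^{*},\ c\in\R.
\end{equation}
Finally, the Fubini-Study metric on $\CPb$ is unobstructed \cite{DF,Fl}, which means that its operator $D$ is onto. It therefore has the bounded right inverse $D^{*}(DD^{*})^{-1}:\cC^{0}\to\cC^{2}$.

Our construction produces a metric of class $\cC^{2}$. The following standard argument shows that this is enough.

\begin{Lemma}\label{L:reg}
Let $g$ be an ASD metric of class $\cC^{2}$ on a smooth 4-manifold $M$. There is a smooth atlas, $C^{3}$-compatible with the given one, in which the conformal class $[g]$ and all closed self-dual 2-forms are smooth. The resulting smooth manifold is diffeomorphic to $M$.
\end{Lemma}
\begin{proof}
On a small ball choose a positive $\cC^{2}$ solution of $6\Delta v+sv=0$, so that $\tilde g=v^{2}g$ is scalar-flat. Harmonic coordinates for $\tilde g$ are of class $\cC^{3}$ \cite{DK}. In them $\tilde g$ is a $\cC^{2}$ solution of the quasilinear second order system
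\[W_{+}=0,\qquad s=0,\qquad \partial_{l}(\tilde g^{ij}\tilde\Gamma^{k}_{ij})=0.\]
Its symbol is injective. Indeed, an element of the kernel has the form \eqref{E:ker} by the first equation, the second gives $c=0$, and the third gives $V=0$. So $\tilde g$ is smooth in these coordinates by elliptic regularity.

If $v'$ is another choice, then $v'/v$ is $\tilde g$-harmonic, hence smooth. The harmonic coordinates of $v'^{2}g$ are therefore smooth functions of those of $\tilde g$. This gives the atlas. Closed self-dual forms are harmonic, so they are smooth in it. By Whitney's theorem, $C^{1}$-diffeomorphic smooth manifolds are diffeomorphic.
\end{proof}

\section{\large\textbf{Scalar-flat K\"ahler metrics on elliptic ruled surfaces}}

In this section we prove Theorem \ref{T:class}. For an ample divisor $H$ on a smooth projective surface $M$, let $\alpha(H)$ be the supremum of the numbers $c$ such that $(M,cD)$ is log canonical for every effective $\mathbb{Q}$-divisor $D\sim_{\mathbb{Q}}H$. Criteria of the following kind originate with Dervan \cite{De} and Li, Shi and Yao \cite{LSY}, and they yield metrics thanks to \cite{CC}. We deduce the form we need from a theorem of K.~Zhang.

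\begin{Proposition}\label{P:crit}
Let $K$ be the canonical class of $M$. Suppose that $K\cdot H=0$, that $H+2K$ and $H-2K$ are nef, and that $\alpha(H)>\frac13$. Then $c_{1}(H)$ contains a scalar-flat K\"ahler metric.
\end{Proposition}
\begin{proof}
Let $\delta$ be the $\delta$-invariant of $H$, and put $s_{H}=\sup\{x: -K-xH\text{ is ample}\}$. For a surface, \cite[Theorem 2.4]{Zh} says that $c_{1}(H)$ contains a K\"ahler metric of constant scalar curvature if
\[K+\delta H\text{ is ample}\qquad\text{and}\qquad\delta>-2\,\frac{K\cdot H}{H^{2}}-s_{H}.\]
By Blum and Jonsson \cite[Theorem A]{BJ}, $\delta\geq\frac32\alpha(H)>\frac12$. Since $xH\pm K$ is ample for all $x>\frac12$, we have $s_{H}\geq-\frac12$, and both conditions hold. The constant scalar curvature is zero because $K\cdot H=0$.
\end{proof}

Let $T$ be an elliptic curve and $\mathcal{N}$ a line bundle of order exactly 4 in $\mathrm{Pic}^{0}(T)$. The ruled surface $Y=\mathbb{P}(\mathcal{O}\oplus\mathcal{N})$ has disjoint sections $S_{0}$ and $S_{\infty}$ of square zero. The fourth power map $\mathcal{N}\to\mathcal{N}^{4}\cong\mathcal{O}$ defines a fibration $Y\to\CP^{1}$. Two of its fibers are $4S_{0}$ and $4S_{\infty}$, and the others are connected unramified 4-fold covers of $T$.

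Let $M$ be the blow-up of $Y$ at a point $p\notin S_{0}\cup S_{\infty}$. We work with numerical classes on $M$. Let $S$ be the class of $S_{0}$, $F$ that of a fiber of the ruling, and $E$ that of the exceptional curve. Then $S$ and $F$ are nef and orthogonal to $E$, and
\[S^{2}=F^{2}=0,\qquad S\cdot F=1,\qquad E^{2}=-1,\qquad K=-2S+E.\]
Define
\[A=2S+F-2E,\qquad H=2S+A=4S+F-2E.\]
We have $H^{2}=4$, $H\cdot K=0$, $K^{2}=-1$, $H\cdot A=2$ and $H+2K=F$.

\begin{Lemma}\label{L:nef}
The classes $A$ and $H-2K$ are nef, and $H$ is ample.
\end{Lemma}
\begin{proof}
The fiber of $Y\to\CP^{1}$ through $p$ gives an irreducible curve $C_{1}$ in the class $4S-E$. We find a second curve from the other minimal model of $M$.

Contract the $(-1)$-curve $E'=F-E$ to a point $p'$ of a ruled surface $Y'$. A section of $Y$ has class $S+lF$ with $l\geq0$. If $l=0$ it lies in a fiber of $Y\to\CP^{1}$, so it is $S_{0}$ or $S_{\infty}$. The corresponding section of $Y'$ has square $2l-1$ if the original one passes through $p$, and $2l+1$ otherwise. So the least square of a section of $Y'$ is 1. There is only one ruled surface over $T$ with this property \cite[V.2.12, V.2.15]{Ha}. It is $\mathrm{Sym}^{2}T$, ruled by the sum map, since this surface has sections of square 1 and no negative curves.

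The reduced fibers of the map $\mathrm{Sym}^{2}T\to T/\{\pm1\}$, $\{x,y\}\mapsto\pm(x-y)$, are the orbits of the translation action of $T$. They are smooth elliptic curves of square zero, so they are orthogonal to $K_{Y'}$, and they have degree 4 or 2 over $T$. Their class is therefore $-2K_{Y'}$ or $-K_{Y'}$. In particular $-K_{Y'}$ is nef, and so is its pull-back $-K+E'=A$.

Let $C_{2}$ be the proper transform of the orbit through $p'$. Its class is $2A-E'$ or $A-E'=2S-E$. The second is impossible, because $(2S-E)\cdot C_{1}=-1$. Hence $C_{2}=4S+F-3E$, and
\[C_{1}^{2}=C_{2}^{2}=-1,\qquad C_{1}\cdot C_{2}=1,\qquad C_{1}+C_{2}=H-2K.\]
The effective divisor $C_{1}+C_{2}$ has degree zero on both of its components, so it is nef.

Finally $2H=F+(H-2K)$. So $H$ is positive on every irreducible curve with $F\cdot C>0$. The remaining curves have class $F$, $E$ or $E'$, and their $H$-degrees are $4$, $2$ and $2$. Since $H^{2}>0$, Nakai's criterion applies.
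\end{proof}

\begin{Lemma}\label{L:alpha}
$\alpha(H)\geq\frac38$.
\end{Lemma}
\begin{proof}
Let $C$ be an irreducible curve with multiplicity $m\geq1$ at a point $x$. Put $d=H\cdot C$ and $j=K\cdot C$. We claim that
\begin{equation}\label{E:mult}
m\leq\tfrac23d\qquad\text{unless }d=1.
\end{equation}
This is clear if $m=1$. If $m\geq2$, then $C$ is not a component of a fiber, so its geometric genus is at least 1. The genus formula, and the Hodge index theorem applied to the orthogonal complement of $H$ and $K$, give
\[m(m-1)\leq C^{2}+K\cdot C\leq\frac{d^{2}}{4}-j^{2}+j\leq\frac{d^{2}}{4}.\]
For $m=2$ this forces $d\geq3$. For $m\geq3$ it gives $d^{2}\geq\frac83m^{2}>\frac94m^{2}$. This proves \eqref{E:mult}.

Now let $D\sim_{\mathbb{Q}}H$ be effective. If no curve with $d=1$ passes through $x$, then $\mathrm{mult}_{x}D\leq\frac23H^{2}=\frac83$. So $\frac38D$ has multiplicity at most 1 at $x$, and it is log canonical there.

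Suppose instead that $x$ lies on a curve $C$ with $d=1$. Since $H\pm2K$ are nef, $j=0$ and $F\cdot C=1$. Thus $C$ is a section, so it is a smooth elliptic curve with $C^{2}=0$. From $1=2S\cdot C+A\cdot C$ we get $A\cdot C=1$. Write $D=aC+D'$, where $D'$ does not contain $C$. Then
\[a\leq A\cdot D=2,\qquad D'\cdot C=1.\]
By inversion of adjunction \cite[Theorem 5.50]{KM}, $(M,C+D')$ is log canonical near $C$. Since $\frac38D\leq C+D'$, so is $(M,\frac38D)$.
\end{proof}

\begin{Theorem}\label{T:one}
The surface $M$ carries a scalar-flat K\"ahler metric in the class $c_{1}(H)$, and it has no nonzero holomorphic vector field.
\end{Theorem}
\begin{proof}
The metric is given by Proposition \ref{P:crit} and Lemmas \ref{L:nef} and \ref{L:alpha}. A holomorphic vector field on $M$ descends to a field on $Y$ which vanishes at $p$. Its projection to $T$ has a zero, so the field is vertical. The vertical fields form the space $H^{0}(T,\mathcal{N}^{-1}\oplus\mathcal{O}\oplus\mathcal{N})$. This is spanned by the Euler field, which is not zero at $p$.
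\end{proof}

\begin{proof}[Proof of Theorem \ref{T:class}]
By \eqref{E:kahler}, (b) implies (a), and by Theorem \ref{T:kim}(i), (a) implies (c). Scalar-flat K\"ahler metrics are known on the rational surfaces in (c) by \cite{RS}, on the $S^{2}$-bundles by \cite{BB}, and on their blow-ups for $\mathbf g\geq2$ by \cite{L2,KP}. The surface of Theorem \ref{T:one} is diffeomorphic to $(S^{2}\times T^{2})\#\CPb$, and Theorem \ref{T:blow} applies to its blow-ups. So (c) implies (b).

These surfaces of genus 1 have no holomorphic vector fields, and they have $\chi=n$ and $\tau=-n$. By Theorem \ref{T:kim}(ii) they carry strictly almost-K\"ahler ASD metrics. So does $S^{2}\times\Sigma_{\mathbf g}$ for $\mathbf g\geq2$, viewed as the projectivization of a stable bundle of degree zero; this is already implicit in \cite[Example 4]{Ki} and \cite{BL}. The remaining cases of the last assertion are part of \cite[Theorem 1]{Ki}.
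\end{proof}

\begin{Remark}
Rollin and Singer also asked whether a 3-point blow-up of $T\times\CP^{1}$ can be scalar-flat K\"ahler. Their argument for four points now applies to three. If $P_{1}-P_{2}$ has order 4, the blow-up of $T\times\CP^{1}$ at $(P_{1},0)$ and $(P_{2},\infty)$ is a 2-point blow-up of a surface $Y$ as above. Blowing up one more general point gives a 2-point blow-up of $M$, which is scalar-flat K\"ahler by Theorem \ref{T:blow}.
\end{Remark}

\section{\large\textbf{The Burns metric}}

We now describe the building block for Theorem \ref{T:stable}. Let $e$ be the Euclidean metric on $\R^{4}$ and $r$ the distance from the origin. Fix a smooth function $\varphi:[0,\infty)\to[0,1]$ which is 1 on $[0,1]$ and 0 on $[2,\infty)$, and write $\varphi_{\ell}=\varphi(r/\ell)$.

A constant self-dual form $\eta$ of length $\sqrt2$ is the K\"ahler form of a complex structure $J$ on $\R^{4}$. Let $\pi:\cB\to\R^{4}$ be the blow-up of the origin with respect to $J$. The closed form $\gamma=\frac i2\partial\bar\partial\log r^{2}$ and the tensor $h=\gamma(\cdot,J\cdot)$ extend smoothly to $\cB$. For $t>0$, the form $\eta+t\gamma$ is the K\"ahler form of the Burns metric
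\begin{equation}\label{E:burns}
b_{t}=e+th=dr^{2}+(r^{2}+t)(\theta_{1}^{2}+\theta_{2}^{2})+r^{2}\theta_{3}^{2},
\end{equation}
where the $\theta_{i}$ are a standard orthonormal coframe on the unit 3-sphere. This metric is scalar-flat K\"ahler \cite{L1}, and it is homothetic to $b_{1}$. The substitution $r=\cot\varrho$ shows that $(1+r^{2})^{-2}b_{1}$ is the Fubini-Study metric on $\CPb=\cB\cup\{\infty\}$, with $\varrho$ the distance from $\infty$.

As is usual in K\"ahler gluing \cite{AP}, we cut off the potential. Put
\[\tilde\gamma=\tfrac i2\partial\bar\partial(\varphi_{1}\log r^{2}),\qquad\tilde h=\tilde\gamma(\cdot,J\cdot),\qquad\beta=D_{e}\tilde h\quad\text{on }\R^{4}\setminus\{0\}.\]

\begin{Lemma}\label{L:moment}
The tensor $\beta$ is supported in $1\leq r\leq2$, and $\int\beta\,d\mu_{e}=-\pi^{2}q(\eta)$.
\end{Lemma}
\begin{proof}
The metrics $e+t\tilde h$ are K\"ahler, and the derivative of their scalar curvature at $t=0$ is $-\frac14\Delta^{2}(\varphi_{1}\log r^{2})$. By \eqref{E:kahler},
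\[\beta=-\tfrac1{16}\Delta^{2}(\varphi_{1}\log r^{2})\,q(\eta).\]
As distributions on $\R^{4}$ we have $\Delta^{2}\log r^{2}=-4\Delta r^{-2}=-16\pi^{2}\delta_{0}$. The compactly supported distribution $\Delta^{2}(\varphi_{1}\log r^{2})$ has total integral zero, so its smooth part has integral $16\pi^{2}$.
\end{proof}

We use weighted H\"older spaces. In each case there is a weight function $\rho>0$ such that, for a small fixed $c$, the balls $B_{x}=B(x,c\rho(x))$ have uniformly bounded geometry after the metric is multiplied by $\rho(x)^{-2}$, and $\rho$ is comparable to $\rho(x)$ on $B_{x}$. The space $\cC^{j}_{\nu}$ has the norm
\[\|f\|_{j,\nu}=\sup_{x}\rho(x)^{\nu}\Big(\sum_{l\leq j}\rho(x)^{l}|\nabla^{l}f|(x)+\rho(x)^{j+1/2}[\nabla^{j}f]_{1/2,B_{x}}\Big).\]
Thus elements of $\cC^{j}_{\nu}$ are $O(\rho^{-\nu})$. We apply \eqref{E:lin} and \eqref{E:quad} on the rescaled balls $B_{x}$. On $\R^{4}$ and on $\cB$ we take $\rho=(1+r^{2})^{1/2}$.

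\begin{Lemma}\label{L:flat}
On $\R^{4}$, the operator $D_{e}:\cC^{2}_{1}\to\cC^{0}_{3}$ has a bounded right inverse $f\mapsto\Gamma*f$. If $f$ is supported in $r\leq400$ and $\int f\,d\mu_{e}=0$, then
\[|\nabla^{j}(\Gamma*f)|\leq C_{j}\,r^{-3-j}\sup|f|\qquad\text{for }r\geq800.\]
\end{Lemma}
\begin{proof}
The operator $D_{e}$ is homogeneous of second order with constant coefficients, and its Fourier multiplier $a(\vartheta)$ is onto for $\vartheta\neq0$. Let $\Gamma$ be the inverse Fourier transform of $a^{*}(aa^{*})^{-1}$. It is a right fundamental solution, smooth away from 0 and homogeneous of degree $-2$.

To estimate $\Gamma*f$ near $x$, split $f$ by a cutoff into a part supported in $B(x,\rho(x)/2)$ and a part vanishing on $B(x,\rho(x)/4)$. For the first part use the usual H\"older estimate for singular integrals, rescaled. For the second, differentiate under the integral sign and use
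\[\int|x-y|^{-2}\rho(y)^{-3}dy\leq C\rho(x)^{-1}.\]
The last assertion follows from $\Gamma*f(x)=\int(\Gamma(x-y)-\Gamma(x))f(y)\,dy$.
\end{proof}

\begin{Lemma}\label{L:burns}
For $t\in[\frac12,\frac32]$, the operator $D_{b_{t}}:\cC^{2}_{1}\to\cC^{0}_{3}$ on $\cB$ has a bounded right inverse $G_{t}$, which is continuous in $t$ in the operator norm.
\end{Lemma}
\begin{proof}
First let $t=1$. The metric $b'=e+(1-\varphi_{\ell})h$ on $\R^{4}$ has $\|b'-e\|_{2,0}\leq C\ell^{-2}$. By \eqref{E:lin} and Lemma \ref{L:flat}, we can fix $\ell$ so large that $D_{b'}$ has a bounded right inverse $G'$. Given $f\in\cC^{0}_{3}$ on $\cB$, put
\[k_{1}=(1-\varphi_{2\ell})\,G'\big((1-\varphi_{2\ell})f\big).\]
Then $f_{1}=f-D_{b_{1}}k_{1}$ is supported in $r\leq4\ell$.

On $\CPb$, with $g_{FS}=\rho^{-4}b_{1}$, use the bounded right inverse to solve $D_{g_{FS}}k_{0}=\rho^{4}f_{1}$. Choose a smooth vector field $V$, depending linearly on $k_{0}(\infty)$, such that $k_{0}-\mathcal{L}_{V}g_{FS}$ vanishes at $\infty$. This tensor is of class $\cC^{2}$, so it and its scaled derivatives are $O(\varrho)=O(\rho^{-1})$. Hence
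\[k_{2}=\rho^{4}(k_{0}-\mathcal{L}_{V}g_{FS})\]
satisfies $\|k_{2}\|_{2,1}\leq C\|f\|_{0,3}$ with respect to $b_{1}$. By \eqref{E:inv}, $D_{b_{1}}k_{2}=f_{1}$. So $f\mapsto k_{1}+k_{2}$ is a bounded right inverse.

By scaling, each $D_{b_{t}}$ has a bounded right inverse. These operators are norm continuous in $t$ by \eqref{E:lin}, so Neumann series give continuous right inverses locally in $t$. We patch them by a partition of unity on $[\frac12,\frac32]$.
\end{proof}

\section{\large\textbf{Gluing of Burns metrics}}

In this section we construct ASD metrics on $X\#n\CPb$. The Burns metrics are attached in clusters of six or seven, and their sizes are used to cancel the average of $W_{+}$ near each cluster.

Choose constant self-dual forms $\eta_{1},\dots,\eta_{6}$ of length $\sqrt2$ along the six axes through the vertices of a regular icosahedron in $\Lambda^{+}\cong\R^{3}$. The cosine of the angle between any two is $\pm1/\sqrt5$, and we choose the signs so that
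\begin{equation}\label{E:angle}
\tfrac12\langle\eta_{1},\eta_{a}\rangle=1/\sqrt5\qquad(a=2,\dots,6).
\end{equation}
We have $|q(\eta_{a})|^{2}=\frac23$, and $\langle q(\eta_{a}),q(\eta_{b})\rangle=-\frac2{15}$ for $a\neq b$. So the $q(\eta_{a})$ are the vertices of a regular simplex centered at zero:
\begin{equation}\label{E:simplex}
\sum_{a=1}^{6}q(\eta_{a})=0,\qquad q(\eta_{1}),\dots,q(\eta_{5})\text{ form a basis of }\cV_{e}.
\end{equation}
We also set $\eta_{7}=\eta_{6}$.

Let $(X,\omega_{X},g_{X})$ be as in Theorem \ref{T:stable}, let $n\geq30$, and put $m=\lfloor n/6\rfloor$. Choose a sequence $x_{1},x_{2},\dots$ in $X$, each point as far as possible from its predecessors. Let $200\epsilon$ be the distance from $x_{m+1}$ to $\{x_{1},\dots,x_{m}\}$, and put
\[\hat g=\epsilon^{-2}g_{X},\qquad\hat\omega=\epsilon^{-2}\omega_{X}.\]
For $\hat g$, the points $x_{1},\dots,x_{m}$ are at least 200 apart, and every point of $X$ is within 200 of one of them. Comparing volumes gives $m\leq C\epsilon^{-4}$. In particular $\epsilon\to0$ as $n\to\infty$.

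The $i$-th chart will mean oriented $\hat g$-normal coordinates $y$ at $x_{i}$ in which $\hat\omega(x_{i})=\eta_{1}$. Define a metric $\bar g$ on $X$ by adding $\varphi(|y|/40)(e-\hat g)$ to $\hat g$ in each chart, so that $\bar g=e$ for $|y|\leq40$. On a ball of any fixed radius in the $i$-th chart we have, with any fixed number of derivatives and uniformly in $i$,
\begin{equation}\label{E:almostflat}
\hat g-e=O(\epsilon^{2}),\qquad\bar g-e=O(\epsilon^{2}),\qquad\hat\omega-\eta_{1}=O(\epsilon).
\end{equation}

In the $i$-th chart mark the points $p_{ia}=(5a,0,0,0)$, where $1\leq a\leq7$ if $i\leq n-6m$, and $1\leq a\leq6$ otherwise. There are $n$ marked points. Blow up each $p=p_{ia}$ using the complex structure of $\eta_{p}=\eta_{a}$. This gives
\[\pi:M\to X,\qquad M\cong X\#n\CPb.\]
Let $\tilde\gamma_{p},\tilde h_{p},\beta_{p}$ be the tensors of Section 4 for $\eta_{p}$, centered at $p$. From now on $r$ is the $\bar g$-distance to the set of marked points, and $U_{p}\subset M$ is the component of $\{r\leq1\}$ lying over $p$.

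The gluing parameters are a small number $\lambda>0$ and a point $u=(u_{ia})$ of the cube $I=[-\frac12,\frac12]^{5m}$. We give $\R^{5m}$ the maximum norm. For $p=p_{ia}$ with $a\leq5$, set $w_{p}=1+u_{ia}$. For $a\geq6$, set $w_{p}=1$ if the cluster has six points and $w_{p}=\frac12$ if it has seven. Define
\[t_{p}=\lambda^{2}w_{p},\qquad g_{u}=\pi^{*}\bar g+\sum_{p}t_{p}\tilde h_{p},\qquad\beta^{u}=\sum_{p}w_{p}\beta_{p},\]
and for $z\in\R^{5m}$ define
\[Bz=\sum_{i=1}^{m}\sum_{a=1}^{5}z_{ia}\beta_{p_{ia}}.\]
For small $\lambda$, $g_{u}$ is a smooth metric on $M$, equal to $b_{t_{p}}$ on $U_{p}$. On $(M,g_{u})$ we use the weight
\[\rho=\big(\lambda^{2}+\min(r,1)^{2}\big)^{1/2}.\]

All constants below, and all smallness conditions on $\epsilon$ and $\lambda$, are independent of $n$ and $u$. The constants are also independent of $\lambda$. The curvature $W_{+}(g_{u})$ vanishes on $U_{p}$, equals $t_{p}\beta_{p}+O(\lambda^{4})$ on the surrounding annulus $1\leq r\leq2$, and is $O(\epsilon^{2})$ elsewhere. Hence
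\begin{equation}\label{E:error}
\|W_{+}(g_{u})-\lambda^{2}\beta^{u}\|_{0,3}\leq C_{1}(\epsilon^{2}+\lambda^{4}).
\end{equation}

We invert the linearized operator modulo the image of $B$, first on $(X,\bar g)$ with unweighted norms.

\begin{Lemma}\label{L:X}
For small $\epsilon$ there are uniformly bounded linear maps $P_{X}:\cC^{0}\to\cC^{2}$ and $\sigma_{X}:\cC^{0}\to\R^{5m}$ such that
\[D_{\bar g}P_{X}+B\sigma_{X}=1,\qquad|\sigma_{X}\beta^{u}-u|\leq\tfrac18\quad\text{for all }u\in I.\]
\end{Lemma}
\begin{proof}
Take a partition of unity $\psi_{1},\dots,\psi_{m}$ with uniformly bounded derivatives such that, in the $i$-th chart, $\psi_{i}$ is supported in $|y|\leq400$ and equals 1 for $|y|\leq40$. Given a section $f$ of $\cV_{\bar g}$, regard $\psi_{i}f$ as a $\cV_{e}$-valued function in the $i$-th chart. By Lemma \ref{L:moment} and \eqref{E:simplex}, there are unique numbers $z_{ia}$ for which
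\[f_{i}=\psi_{i}f-\sum_{a=1}^{5}z_{ia}\beta_{p_{ia}}\]
has Euclidean integral zero. Put $\sigma'f=z$. Then $\|\sigma'\|\leq C$ and $\|f_{i}\|_{0}\leq C\|f\|_{0}$. By \eqref{E:simplex} we also have $\sigma'\beta^{u}=u$.

For $R\geq800$, and $\epsilon$ small in terms of $R$, define
\[P'f=\sum_{i}k_{i},\qquad k_{i}=\varphi(|y|/R)\,(\Gamma*f_{i})\quad\text{in the $i$-th chart}.\]
By Lemma \ref{L:flat}, $\|k_{i}\|_{2}\leq C\|f\|_{0}$ and $\|D_{e}k_{i}-f_{i}\|_{0}\leq CR^{-5}\|f\|_{0}$, with $C$ independent of $R$. By \eqref{E:lin} and \eqref{E:almostflat}, replacing $D_{e}$ by $D_{\bar g}$ adds an error of at most $C_{R}\epsilon^{2}\|f\|_{0}$. A unit ball meets the supports of at most $CR^{4}$ of these terms. Therefore $\|P'\|\leq C_{R}$ and
\[D_{\bar g}P'+B\sigma'=1+\cE,\qquad\|\cE\|\leq CR^{-1}+C_{R}\epsilon^{2}.\]
Fix $R$ large, then take $\epsilon$ small, and set $P_{X}=P'(1+\cE)^{-1}$ and $\sigma_{X}=\sigma'(1+\cE)^{-1}$. The bound for $\sigma'$ does not involve $R$, so $|\sigma_{X}\beta^{u}-u|\leq C\|\cE\|$ can be made less than $\frac18$.
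\end{proof}

\begin{Lemma}\label{L:M}
For small $\epsilon$ and $\lambda$ there are linear maps $P_{u}:\cC^{0}_{3}\to\cC^{2}_{1}$ and $\sigma_{u}:\cC^{0}_{3}\to\R^{5m}$ on $M$, norm continuous in $u\in I$ and bounded by a uniform constant $C_{2}$, such that
\[D_{g_{u}}P_{u}+B\sigma_{u}=1,\qquad|\sigma_{u}\beta^{u}-u|\leq\tfrac14.\]
\end{Lemma}
\begin{proof}
A dilation identifies $(U_{p},\lambda^{-2}g_{u})$ with a domain in $(\cB,b_{w_{p}})$. Under this rescaling the norms $\|k\|_{2,1}$ and $\|Dk\|_{0,3}$ change by the same factor. So Lemma \ref{L:burns} gives uniformly bounded right inverses $G_{p}$ of $D_{b_{t_{p}}}$. For $f\in\cC^{0}_{3}$ put
\[k'=\sum_{p}\varphi_{1/2}\,G_{p}(\varphi_{1/4}f|_{U_{p}}),\qquad f'=f-D_{g_{u}}k'.\]
The summands have disjoint supports, so $\|k'\|_{2,1}\leq C\|f\|_{0,3}$. The section $f'$ vanishes for $r\leq\frac14$. We may thus regard it as a section of $\cV_{\bar g}$ on $X$, with $\|f'\|_{0}\leq C\|f\|_{0,3}$. Put
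\[k''=(1-\varphi_{\lambda})P_{X}f',\qquad P'f=k'+k'',\qquad\sigma'f=\sigma_{X}f'.\]
Then $\|k''\|_{2,0}\leq C\|f\|_{0,3}$, so $P'$ and $\sigma'$ are uniformly bounded. We have $D_{g_{u}}P'+B\sigma'=1+\cE$, where
\[\cE f=D_{g_{u}}k''+B\sigma_{X}f'-f'.\]

Where $r\leq3\lambda$, only the first term is present, and its $\cC^{0}_{2}$ norm is at most $C\|f\|_{0,3}$. In this region $\rho\leq4\lambda$. Where $r\geq2\lambda$, we have $\cE f=(D_{g_{u}}-D_{\bar g})P_{X}f'$ and $\|g_{u}-\bar g\|_{2,2}\leq C\lambda^{2}$. By \eqref{E:lin}, the $\cC^{0}_{4}$ norm of $\cE f$ in this region is at most $C\lambda^{2}\|f\|_{0,3}$. Since $\rho\geq\lambda$, the two estimates together give
\[\|\cE f\|_{0,3}\leq C\lambda\|f\|_{0,3}.\]

Set $P_{u}=P'(1+\cE)^{-1}$ and $\sigma_{u}=\sigma'(1+\cE)^{-1}$. For $f=\beta^{u}$ we have $k'=0$, so $\sigma'\beta^{u}=\sigma_{X}\beta^{u}$ and $|\sigma_{u}\beta^{u}-u|\leq\frac18+C\lambda$. When the bundles $\cV_{g_{u}}$ are identified with the one for $u=0$, every operator used is norm continuous in $u$.
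\end{proof}

We now tie the two small parameters together by
\begin{equation}\label{E:tie}
\lambda^{2}=(1+8C_{1}C_{2})\,\epsilon^{2}.
\end{equation}

\begin{Proposition}\label{P:asd}
For all large $n$ there are $u\in I$ and a symmetric tensor $k$ with $\|k\|_{2,1}\leq C\lambda^{2}$ such that $g_{u}+k$ is an ASD metric on $M$.
\end{Proposition}
\begin{proof}
By \eqref{E:error} and \eqref{E:tie}, $\|W_{+}(g_{u})\|_{0,3}\leq C_{3}\lambda^{2}$. On the ball $\|f\|_{0,3}\leq2C_{3}\lambda^{2}$ consider the map
\[f\mapsto-W_{+}(g_{u})-Q_{g_{u}}(P_{u}f).\]
Since $\rho\geq\lambda$, we have $\|P_{u}f\|_{2,0}\leq C\lambda$ on this ball. The scaled form of \eqref{E:quad} is
\[\|Q_{g_{u}}(k)-Q_{g_{u}}(k')\|_{0,3}\leq C(\|k\|_{2,0}+\|k'\|_{2,0})\|k-k'\|_{2,1}.\]
So the map has Lipschitz constant $C\lambda$, and $\|Q_{g_{u}}(P_{u}f)\|_{0,3}\leq C\lambda^{3}$. For large $n$ it is a contraction of the ball, and its fixed point $f_{u}$ is continuous in $u$. By Lemma \ref{L:M},
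\[W_{+}(g_{u}+P_{u}f_{u})=-B\sigma_{u}f_{u}.\]

It remains to choose $u$. The fixed point equation, \eqref{E:error} and \eqref{E:tie} give
\[|u+\lambda^{-2}\sigma_{u}f_{u}|\leq|u-\sigma_{u}\beta^{u}|+C_{1}C_{2}(\epsilon^{2}\lambda^{-2}+\lambda^{2})+C\lambda\leq\tfrac14+\tfrac18+C\lambda.\]
For large $n$, the continuous map $u\mapsto u+\lambda^{-2}\sigma_{u}f_{u}$ therefore sends $I$ to itself. By Brouwer's theorem it has a fixed point. There $\sigma_{u}f_{u}=0$, and we take $k=P_{u}f_{u}$.
\end{proof}

\begin{Remark}
So far $\omega_{X}$ has served only to choose the frames at the points $x_{i}$. With arbitrary oriented frames, Proposition \ref{P:asd} and Lemma \ref{L:reg} give a proof of Taubes' theorem.
\end{Remark}

\section{\large\textbf{Self-dual harmonic 2-forms}}

Let $g=g_{u}+k$ be the metric of Proposition \ref{P:asd}. We show that it has a closed self-dual 2-form without zeros. Superscripts $\pm$ refer to the Hodge star of $g$.

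On the unit ball around a marked point $p$, write
\[\hat\omega=\phi\,\eta_{p}+\zeta+\nu.\]
Here $\phi$ is a function, $\zeta$ has type $(2,0)+(0,2)$ for the complex structure of $\eta_{p}$, and $\nu$ is anti-self-dual for $e$. Since $\hat\omega$ is self-dual for $\hat g$, \eqref{E:almostflat} shows that $\nu$ and its derivatives are $O(\epsilon^{2})$. The derivatives of $\phi$ and $\zeta$ are $O(\epsilon)$. By \eqref{E:angle}, the number $c_{p}=\phi(p)$ is within $O(\epsilon)$ of $1$ or of $1/\sqrt5$. Define a smooth closed 2-form on $M$ by
\[\Omega=\pi^{*}\hat\omega+\sum_{p}c_{p}t_{p}\tilde\gamma_{p}.\]

\begin{Lemma}\label{L:Omega}
For large $n$ we have $|\Omega|_{g}\geq\frac12$ everywhere, and
\[\|\Omega^{-}\|_{2,1}\leq C\lambda^{2},\qquad\|\Omega^{-}\|_{L^{2}}\leq C.\]
\end{Lemma}
\begin{proof}
On $r\geq\frac12$, both $\Omega-\hat\omega$ and $g-\hat g$ are $O(\lambda^{2})$ in $\cC^{2}$, which gives the first two assertions there. On $U_{p}$,
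\begin{equation}\label{E:Omega}
\Omega=\phi\,(\eta_{p}+t_{p}\gamma)+\pi^{*}\zeta+\big[(c_{p}-\phi)t_{p}\gamma+\pi^{*}\nu\big].
\end{equation}
The first term is a multiple of the K\"ahler form of $b_{t_{p}}$, and the second has type $(2,0)+(0,2)$. So they are orthogonal and self-dual for $b_{t_{p}}$, and their sum has length at least $\sqrt2\,\phi\geq\sqrt{2/5}-C\epsilon$.

By \eqref{E:burns} and scaling, a form with bounded derivatives on the unit ball pulls back to a form which is uniformly bounded in $\cC^{2}_{0}$, and $\|\gamma\|_{2,2}\leq C$. Since $c_{p}-\phi$ vanishes at $p$, we have $\|c_{p}-\phi\|_{2,-1}\leq C\epsilon$. Thus $\Omega$ is bounded in $\cC^{2}_{0}$, and the bracket in \eqref{E:Omega} is $O(\lambda^{2})$ in $\cC^{2}_{1}$. Passing from $b_{t_{p}}$ to $g$ changes the metric and the Hodge star by $O(\lambda^{2})$ in $\cC^{2}_{1}$, hence by $O(\lambda)$ pointwise. This proves the first two assertions.

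Finally, $\int_{U_{p}}\rho^{-2}d\mu\leq C$ by \eqref{E:burns}. Hence $\int_{M}\rho^{-2}d\mu\leq C\epsilon^{-4}$, and $\|\Omega^{-}\|^{2}_{L^{2}}\leq C\lambda^{4}\epsilon^{-4}\leq C$ by \eqref{E:tie}.
\end{proof}

Let $\mathcal{H}$ be the $g$-harmonic representative of $[\Omega]$, and put
\[\omega=\mathcal{H}^{+},\qquad\xi=\omega-\Omega.\]
Then $\omega$ is closed and self-dual. The exact form $\Omega-\mathcal{H}$ is $L^{2}$-orthogonal to $\mathcal{H}^{-}$, and its self-dual and anti-self-dual parts have equal $L^{2}$ norms. Hence
\begin{equation}\label{E:L2}
\|\xi\|^{2}_{L^{2}}=\|\mathcal{H}^{-}\|^{2}_{L^{2}}+2\|(\Omega-\mathcal{H})^{-}\|^{2}_{L^{2}}\leq2\|\Omega^{-}\|^{2}_{L^{2}}\leq C.
\end{equation}
Since $\xi^{-}=-\Omega^{-}$, the form $\xi$ solves the elliptic system
\begin{equation}\label{E:system}
d\xi=0,\qquad d*_{g}\xi=2\,d\Omega^{-}.
\end{equation}
The bound \eqref{E:L2} is not small. The next proposition shows that $\xi$ is nevertheless small pointwise.

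\begin{Proposition}\label{P:xi}
$\|\xi\|_{2,0}\to0$ as $n\to\infty$.
\end{Proposition}
\begin{proof}
We first show that
\begin{equation}\label{E:bulk}
\sup_{r\geq1}|\xi|\to0.
\end{equation}
If not, then along a sequence $n\to\infty$ there are points $y_{n}$ with $r(y_{n})\geq1$ at which $|\xi|$ is bounded below by a positive constant. Work in one of our charts in which $|y_{n}|\leq200$. These charts exhaust $\R^{4}$, and the marked points are uniformly separated. After passing to a subsequence, the marked points converge to a closed discrete set $Z\subset\R^{4}$, and $y_{n}\to y_{\infty}\notin Z$.

On compact subsets of $\R^{4}\setminus Z$ we have $g\to e$ and $\Omega^{-}\to0$ in $\cC^{2}$. By \eqref{E:L2} and interior estimates for \eqref{E:system}, a subsequence of the forms $\xi$ converges in $C^{2}_{loc}$. The limit $\xi_{\infty}$ is closed, self-dual and square integrable on $\R^{4}\setminus Z$, and $\xi_{\infty}(y_{\infty})\neq0$. Since $\|d\varphi_{\ell}\|_{L^{2}(\R^{4})}\to0$ as $\ell\to0$, cutting off near $Z$ shows that $\xi_{\infty}$ is weakly closed on all of $\R^{4}$. It is then also coclosed, so its components are harmonic functions in $L^{2}(\R^{4})$. They must vanish, and this contradiction proves \eqref{E:bulk}.

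Now put $\mu=\sup_{M}|\xi|$. Schauder estimates for \eqref{E:system} on the rescaled balls $B_{x}$ give
\begin{equation}\label{E:schauder}
\|\xi\|_{2,0}\leq C(\mu+\|\Omega^{-}\|_{2,0})\leq C(\mu+\lambda).
\end{equation}
So it is enough to show that $\mu\to0$.

On $U_{p}$ we use the metric $b=b_{t_{p}}$ for all norms and operators, and we write $\xi=\xi_{+}+\xi_{-}$ for the splitting with respect to $b$. Then $\xi_{-}=-\Omega^{-}+\frac12(*_{g}-*_{b})\xi$. By Lemma \ref{L:Omega}, Proposition \ref{P:asd} and \eqref{E:schauder},
\[\|\xi_{-}\|_{2,1}\leq C\lambda^{2}(1+\mu).\]
Since $\xi$ is closed, $d\xi_{+}=-d\xi_{-}$ and $d^{*}\xi_{+}=d^{*}\xi_{-}$. The metric $b$ is scalar-flat and ASD, so \eqref{E:weitz} gives
\[\nabla^{*}\nabla\xi_{+}=(dd^{*}-d^{*}d)\xi_{-}.\]
The smooth function $v=(r^{2}+t_{p})^{-1/2}$ is comparable to $\rho^{-1}$. Thus $|\nabla^{*}\nabla\xi_{+}|\leq Lv^{3}$ with $L=C\lambda^{2}(1+\mu)$. On the other hand, by \eqref{E:burns},
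\[\Delta v=-\frac{1}{r(r^{2}+t_{p})}\frac{d}{dr}\Big(r(r^{2}+t_{p})\frac{dv}{dr}\Big)=(2-r^{2}v^{2})v^{3}\geq v^{3}.\]
By Kato's inequality, $\Delta(|\xi_{+}|-2Lv)<0$ wherever $\xi_{+}\neq0$. So $|\xi_{+}|-2Lv$ has no positive interior maximum. Since $v\leq\sqrt2/\lambda$, we obtain
\[\sup_{U_{p}}|\xi|\leq\sup_{\partial U_{p}}|\xi|+C\lambda(1+\mu).\]
Together with \eqref{E:bulk}, this gives $\mu\leq o(1)+C\lambda(1+\mu)$. Hence $\mu\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stable}]
By Lemma \ref{L:Omega} and Proposition \ref{P:xi}, the closed self-dual form $\omega=\Omega+\xi$ has no zeros when $n$ is large. So $g'=|\omega|_{g}\,g/\sqrt2$ is an almost-K\"ahler ASD metric. By Lemma \ref{L:reg} it gives a smooth such metric on $X\#n\CPb$.

Suppose that $g'$ were K\"ahler, hence scalar-flat, for infinitely many $n$. Take $p=p_{12}$, so that $\eta_{p}=\eta_{2}$, and dilate $U_{p}$ by $t_{p}^{-1/2}$. By Propositions \ref{P:asd} and \ref{P:xi} and by \eqref{E:Omega}, we have convergence in $C^{2}_{loc}(\cB)$:
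\[t_{p}^{-1}g\to b_{1},\qquad t_{p}^{-1}\omega\to\omega_{\infty}=\tfrac1{\sqrt5}(\eta_{2}+\gamma)+\pi^{*}\big(\eta_{1}-\tfrac1{\sqrt5}\eta_{2}\big).\]
So $|\omega_{\infty}|\,b_{1}$ is scalar-flat. Since $b_{1}$ is scalar-flat too, $|\omega_{\infty}|^{1/2}$ is harmonic on $\cB$. But $d\mu_{e}=r^{2}(1+r^{2})^{-1}d\mu_{b_{1}}$, and therefore
\[|\omega_{\infty}|^{2}=\frac25+\frac85\cdot\frac{r^{2}}{1+r^{2}}.\]
This function is not constant and attains its minimum on the exceptional curve, contrary to the maximum principle. Thus $g'$ is strictly almost-K\"ahler for all large $n$.

Finally, on $r\geq\lambda^{1/2}$ both $g-\hat g$ and $\Omega-\hat\omega$ are $O(\lambda)$ pointwise. By Proposition \ref{P:xi}, the $C^{0}$ distance from $(\epsilon^{2}g',\epsilon^{2}\omega)$ to $(g_{X},\omega_{X})$ on this set tends to zero. Its complement in $X$ consists of $n$ disjoint balls, whose total $g_{X}$-volume is at most $Cn\epsilon^{4}\lambda^{2}\leq C\lambda^{2}$. This proves the second assertion.
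\end{proof}

\end{document}
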